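# Convergence in law of renormalized Euler schemes for rough fractional diffusions with Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stochastic differential equation (SDE) driven by a fractional Brownian motion (fBm) with Hurst parameter $H\in(\frac14,\frac12)$ is usually solved by rough path methods, which require more than one derivative of the diffusion coefficient $\sigma$. We show that for periodic, uniformly elliptic $\sigma$, Hölder continuity of order $\gamma>\frac1{2H}-1$ suffices once the drift is renormalized. We first prove a limit theorem of Stroock–Varadhan type: under a bound on their mean displacement, Euler schemes and smooth rough equations converge in law if and only if their means converge. The limit is determined by $\sigma$ and one distribution, the effective drift. We then show that every effective drift of regularity $\gamma+1-\frac1H$ is attained by an Euler scheme with a deterministic correction. This scheme converges in total variation at any rate below $H(1+\gamma)-\frac12$. The limit theorem fails when $\gamma<\frac1{2H}-1$.

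*AMS subject classifications.* Primary 60H10; secondary 60G22, 60H35, 60L20.

*Key words.* Fractional Brownian motion, Euler scheme, Hölder coefficients, renormalization, convergence in law.

## 1. Introduction

Let $B$ be an $m$-dimensional fBm with Hurst parameter $H\in(\frac14,\frac12)$. This paper concerns the equation on $\mathbb R^d$
$$X_t=x+\int_0^tb(X_s)\,ds+\int_0^t\sigma(X_s)\,dB_s,\qquad t\in[0,1].\tag{1.1}$$
Suppose $\sigma\in C^\gamma$. With the lift of Coutin and Qian [5], rough path theory gives existence for $\gamma>\frac1H-1$ and uniqueness for $\gamma>\frac1H$; see [6, 11]. For elliptic $\sigma$ and $H>\frac13$, Matsuda and Mayorcas [18] proved pathwise uniqueness for $\gamma>\frac1H-1$, and they asked what is needed for uniqueness in law. All these conditions force $\sigma$ to be differentiable. For additive noise and $b\in C^\alpha$, strong well-posedness holds when $\alpha>1-\frac1{2H}$ [4], and Butkovsky and Mytnik [2] obtained weak well-posedness when $\alpha>\frac12-\frac1{2H}$.

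We approximate (1.1) by schemes of the form
$$X_t=X_{kh}+b_h(X_{kh})(t-kh)+\sigma(X_{kh})(B_t-B_{kh}),\qquad kh\le t\le(k+1)h.\tag{1.2}$$
The naive choice $b_h=b$ diverges in general when $H<\frac12$. In their search for a fractional version of the Euler–Maruyama scheme, Hu, Liu and Nualart [13] introduced the modified Euler scheme. At grid points it is (1.2) with
$$b_h=b+\tfrac12h^{2H-1}\sum_{j=1}^m\nabla\sigma^j\sigma^j .$$
They found its rate and error distribution for $H>\frac12$, and Liu and Tindel [17] treated $H>\frac13$. Higher-order schemes for $H>\frac14$ are studied in [10], and Hölder drifts with $H>\frac12$ in [20]. In each of these works $\sigma$ has several derivatives.

The Brownian theory goes much further. By the results of Stroock and Varadhan [21], an elliptic diffusion with continuous coefficients is determined by its infinitesimal mean and covariance, and Markov chains that match them converge to it. For $\gamma$-Hölder coefficients the Euler–Maruyama scheme has weak order $\gamma/2$ [19]. These results rest on martingales and on the Markov property. We ask whether they have a counterpart for (1.1), where neither is available.

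We give a positive answer for periodic, uniformly elliptic $\sigma\in C^\gamma$ under the condition
$$\frac1{2H}-1<\gamma\le1.\tag{1.3}$$
This range is nonempty exactly when $H>\frac14$, and its lower end tends to zero as $H\uparrow\frac12$.

Our first result (Theorem 5.1) concerns sequences of schemes (1.2), or of equations (1.1) with smooth coefficients, whose diffusion coefficients are bounded in $C^\gamma$ and tend to $\sigma$. The drifts may diverge. It is enough that
$$|\mathbb EX_t^x-x|\le Ct^{H(1+\gamma)}\tag{1.4}$$
uniformly along the sequence. We prove that such a sequence converges in law if and only if its means converge. The limit solves the equation in the local sense that, for all $p<\infty$ and $\varepsilon>0$,
$$\|X_t-X_s-\sigma(X_s)(B_t-B_s)\|_p\le C|t-s|^{H(1+\gamma)-\varepsilon}.$$
Its law depends only on $\sigma$ and on a distribution $\mathbf b$ computed from the means, which we call the effective drift.

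Our second result (Theorem 6.1) shows that such sequences always exist. For every $\sigma$ as above and every $\mathbf b\in C^{\gamma+1-1/H}$, there are trigonometric polynomials $b_h$ for which (1.2) converges to the limit with effective drift $\mathbf b$, and
$$d_{TV}(X^h_1,X_1)\le Ch^{H(1+\gamma)-1/2-\varepsilon}.\tag{1.5}$$
Mollified rough equations with a drift counterterm have the same limit. At $\gamma=1$ the exponent in (1.5) is, up to $\varepsilon$, the exponent $2H-\frac12$ of [13, 17]. At $H=\frac12$ it would be the order $\gamma/2$ of [19]. For additive noise both results hold for all $H<\frac12$ and all effective drifts of regularity above $-\frac1{2H}$.

Three limitations should be stated. The coefficients are periodic. The convergence is in law, and we do not claim that the limit is a function of $B$. Finally, $b_h$ is obtained from a finite system of moment equations and has no closed formula.

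The proof starts from the decomposition of $B$ into a stationary Gaussian process $R$ and an independent Brownian motion, which is visible in Takenaka's representation [22]. Given $R$, the approximations are Markov, as in the rough SDEs of [9]. Over a time $t$ the Brownian part smooths at scale $t^{1/2}$, while freezing $\sigma$ costs $t^{H(1+\gamma)}$. By (1.3) the second quantity is the smaller one. We compare the conditional transition kernels from one time scale to the next and show that only a deterministic drift can grow faster than logarithmically. That drift is then tuned by a degree argument.

The strategy of tuning one unstable direction comes from the renormalization group; see Bricmont and Kupiainen [1] and Kupiainen [15]. We also use the martingale decomposition behind Lê's stochastic sewing lemma [16]. For Brownian SDEs, drifts that need additional data to determine a solution appear in [3, 8]. The obstruction below (1.3) is a variance blowup of the kind studied by Hairer [12].

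Section 2 fixes the notation. Section 3 bounds sums of local functionals of $R$, and Section 4 applies this bound to the conditional kernels. The limit theorem is proved in Section 5, and the scheme is constructed in Section 6. Section 7 shows that the limit theorem fails below (1.3). Two auxiliary lemmas are left to the Appendix.

## 2. Preliminaries and notation

Assume (1.3) and set
$$\rho=H(1+\gamma)-\tfrac12\in(0,H\gamma),\qquad \alpha=\gamma+1-\tfrac1H=\frac{\rho-1/2}{H}<0 .$$
Fix $\Lambda\ge1$ and $\varepsilon\in(0,\rho/8)$. "Periodic" means $2\pi\mathbb Z^d$-periodic. We write $\|\cdot\|$ for the supremum norm, $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $C^\alpha$ for the periodic Besov space $B^\alpha_{\infty,\infty}$. For $I=[s,t]$ we put $B_I=B_t-B_s$, and likewise for other processes. Let $\Sigma(\Lambda)$ be the set of periodic $\sigma:\mathbb R^d\to\mathbb R^{d\times m}$ with $\|\sigma\|_{C^\gamma}\le\Lambda$ and $\sigma\sigma^T\ge\Lambda^{-1}\mathrm{Id}$.

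Let $c_0\ge2$ be an absolute constant that bounds the finitely many exponents denoted by $c$ in Section 4. Set $c_1=4c_0+2$ and $\kappa=\varepsilon/(4c_0)$, and take $c_2\ge1$ with $(1+\kappa)^{c_2}\ge c_1$. Define
$$t_j=2^{-j},\qquad j^+=\lceil(1+\kappa)j\rceil,\qquad j^-=\lfloor j/(1+\kappa)\rfloor,\qquad p_j=j^{c_2}.$$
Then $p_{j^+}\ge c_1p_j$.

An integer $j_0$ is chosen last. Constants $C$ depend on $H,\gamma,\varepsilon,\Lambda,d,m$, but not on $j_0$. We take $j_0$ so large that finitely many quantities of the form $C/j$ or $Cj^Ct_j^{\delta}$, with $\delta>0$, are small for $j\ge j_0$. Any larger $j_0$ works as well.

### 2.1. Elements of rough path theory

We use the following facts; see [5] and [11], Chapters 10 and 15. Let $\frac14<H'<H$. The fBm has a canonical geometric lift. Its restriction to an interval is a measurable function of the increments of $B$ there, and its homogeneous $H'$-Hölder norm has Gaussian tails.

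If $b$ and $\sigma$ are smooth and bounded with bounded derivatives, then (1.1) generates a flow that depends continuously on the coefficients. For smooth $f$,
$$|X_t-X_s|\le\mathcal N|t-s|^{H'},\qquad\Big|\int_s^t(f(X_u)-f(X_s))\,dB_u\Big|\le\mathcal N\|\nabla f\|_{C^5}|t-s|^{2H'}.\tag{2.1}$$
Here $\mathcal N$ is a polynomial in the norm of the lift. It does not depend on $x$, and it depends on $b,\sigma$ only through their $C^6$ norms.

### 2.2. Approximating systems and their effective drift

A *system* is a triple $\mathcal S=(h,\sigma,b)$ with periodic coefficients, of one of two kinds.

- If $h=t_N$, the coefficients are continuous and $X^x$ is the scheme (1.2) with drift $b$, started at $x$.
- If $h=0$, the coefficients are smooth and $X^x$ solves (1.1). In this case we put $N=\infty$.

The mean displacement and mean velocity are
$$\mu_t(x)=\mathbb EX^x_t-x,\qquad v_j=\mu_{t_j}/t_j.$$
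For a scheme, $v_j=b$ when $j\ge N$.

Fix a smooth radial $\chi$ that equals $1$ on the unit ball and is supported in the ball of radius $2^{H/2}$. Let $S_j$ be the Fourier multiplier $\chi(\cdot/\lambda_j)$, where $\lambda_j=2^{jH}/j$. These operators have norm at most some $C_S\ge1$ on bounded functions, and $S_iS_j=S_j$ for $i>j\ge j_0-1$.

**Definition 2.1.** A system is *admissible* if $\sigma\in\Sigma(2\Lambda)$, $h\le t_{j_0}$ and
$$\|\mu_{t_j}\|\le t_j^{H(1+\gamma)-2\varepsilon}\qquad\text{for all }j\ge j_0.$$
The *effective drift* of a system is the distribution
$$\mathbf b(\mathcal S)=S_{j_0}v_{j_0}+\sum_{j>j_0}(S_j-S_{j-1})v_j .$$

Thus each frequency of the mean velocity is measured over a time slightly shorter than the time needed to travel one wavelength. Condition (1.4) implies the required bound on the means once $j_0$ is large. The effective drifts of admissible systems are bounded in $C^{\alpha-3\varepsilon/H}$, because the $j$th term has its spectrum in an annulus of radius comparable to $\lambda_j$.

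Put $e_j=S_j(v_{j+1}-v_j)$. Summation by parts gives
$$S_{l-1}v_l=S_{l-1}\Big(\mathbf b(\mathcal S)+\sum_{j_0\le i<l}e_i\Big),\qquad l\ge j_0.\tag{2.2}$$

### 2.3. A Brownian component of the fBm

Let $\xi$ be an $\mathbb R^m$-valued white noise on the set of intervals $(a,a')\subset\mathbb R$, with control measure
$$\nu(da\,da')=H(1-2H)(a'-a)^{2H-2}\mathbf 1_{\{0<a'-a\le1\}}\,da\,da'.$$
Let $R$ be a continuous version of $R_t=\xi(a<t<a')$. This process is stationary. For $t\le1$, each component of $R_t-R_0$ has variance
$$2H(1-2H)\int_0^1(l\wedge t)\,l^{2H-2}\,dl=t^{2H}-2Ht.$$
We may therefore assume that
$$B_t=R_t-R_0+W_t,\qquad t\in[0,1],$$
where $W$ is a Brownian motion with covariance $2Ht\,\mathrm{Id}$, independent of $\xi$.

Let $\mathcal F_t$ be generated by the variables $\xi(f)$ such that $f(a,a')$ vanishes for $a>t$ and does not depend on $a'$ when $a'>t$. This is a filtration, and $R$ is adapted to it.

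### 2.4. Conditional kernels

Let $I=[s,t]$, with endpoints in $h\mathbb Z$ if $h>0$. Start the system from $x$ at time $s$, and let $K_I(x,\cdot)$ be its law at time $t$ given $R$. This kernel depends only on the increments of $R$ on $I$. Since $W$ has independent increments, $K_{I\cup I'}=K_IK_{I'}$ for consecutive intervals.

Let $Q_I(x,\cdot)$ be the law of $x+\sigma(x)B_I$ given $R$, and let $Q^M_I$ be the same kernel for a constant matrix $M$. With $\langle z\rangle_t=1+|z|/\sqrt t$, define for a signed kernel $A$
$$w_I(x,y)=\langle y-x-\sigma(x)R_I\rangle_{|I|}^2,\qquad |A|_I=\sup_x\int w_I(x,y)\,|A|(x,dy).$$
Our kernels are weakly continuous in $x$. By lower semicontinuity the supremum may be restricted to rational $x$, so it is measurable.

For $I=[0,t_j]$ we write $K_j$, $Q_j$ and $\|A\|_{j,p}=\||A|_I\|_p$. Taking first moments, we see that
$$\sqrt{t_j}\,\|v_j\|\le\|K_j-Q_j\|_{j,1}.\tag{2.3}$$

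Finally, let $M,M'$ be values of functions in $\Sigma(2\Lambda)$, and put $\delta=|z-z'|/\sqrt s+|M-M'|$. Differentiating the Gaussian density in its mean and covariance gives
$$\int\langle y-z\rangle_s^2\,\big|\mathrm{Law}(z+MW_s)-\mathrm{Law}(z'+M'W_s)\big|(dy)\le C\delta(1+\delta)^2.\tag{2.4}$$

## 3. An estimate in $L^p$ for sums of local functionals

In this section we show that a sum of local functionals along $R$ has square-root size as soon as its means do.

**Proposition 3.1.** *Let $j_0\le j<j'\le2j$, $\tau=t_{j'}$ and $q\ge2$. Let $M$ be a value of a function in $\Sigma(2\Lambda)$. For a Borel function $F$, set*
$$F_k(y)=F\big(y,(R_{k\tau+r}-R_{k\tau})_{0\le r\le\tau}\big),$$
*and assume $\|\sup_y|F_0(y)|\|_q\le\theta\sqrt\tau$. For $j\le i\le j'$ define*
$$V_i(x)=\frac1{t_i}\sum_{0\le k<t_i/\tau}\mathbb EF_k(x+MB_{k\tau}),\qquad \ell=\max_{j<i\le j'}\sqrt{t_i}\,\|S_{i-1}V_i\|.$$
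*Then*
$$\|S_j(V_{j+1}-V_j)\|\le C\big(j^{-1}\|S_jV_{j+1}\|+\theta/\sqrt{t_j}\big),\tag{3.1}$$
*and for all $y$ and $0\le k_1<k_2\le t_j/\tau$,*
$$\Big\|\sum_{k_1\le k<k_2}F_k(y+MR_{k\tau})\Big\|_q\le q\,j^C\sqrt{(k_2-k_1)\tau}\,(\theta+\ell).\tag{3.2}$$

*Proof.* Let $P_\varsigma$ denote convolution with the centered Gaussian law of covariance $\varsigma MM^T$.

*Step 1.* Fix $k$, and put $s=k\tau$ and $I=[s,s+\tau]$. Write $R_s=A_k+\Pi_k$, where
$$A_k=\xi(a<s,\ a'\in I),\qquad \Pi_k=\xi(a<s,\ a'>s+\tau).$$
Let $\mathcal X$ be the Gaussian space generated by $\xi$ on the intervals with an endpoint in $I$. Both $F_k$ and $A_k$ are measurable with respect to $\mathcal X$. The function
$$u(y)=\tau^{-1}\mathbb EF_k(y+MA_k)$$
does not depend on $k$, and $\|u\|\le\theta/\sqrt\tau$.

We need two properties of $\nu$. First, its density is nonincreasing in $a'$. Hence for every $g$,
$$\int_{a<0,\ a'\in I}g(a)^2\,d\nu\le\frac1{k+1}\int_{a<0<a'<s+\tau}g(a)^2\,d\nu.\tag{3.3}$$
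Second, for $k\ge1$ the components of $\Pi'_k=\xi(0<a<s,\ a'>s+\tau)$ have a variance $\varsigma'_k$ comparable to $s^{2H}$. For the lower bound, keep only $2s<a'<3s$.

*Step 2.* We compute the means. For $k\ge1$ we have $B_s=A_k-Y_k+G_k$, where
$$Y_k=\xi(a<0,\ a'\in I),\qquad G_k=\Pi_k'-\xi(a<0<a'<s)+W_s.$$
The variable $G_k$ is independent of $\mathcal X$, which contains $Y_k$. Its components have a variance $\varsigma_k$ comparable to $s^{2H}$. By (3.3), $\|Y_k\|_2\le Cs^H/\sqrt k$.

Average first over $G_k$, and use $\|\nabla P_{\varsigma_k}f\|\le Cs^{-H}\|f\|$ to remove $Y_k$. This gives
$$|\mathbb EF_k(x+MB_s)-\tau P_{\varsigma_k}u(x)|\le C\theta\sqrt{\tau/(k+1)}.$$
The same holds for $k=0$ with $\varsigma_0=0$. Let $\mathcal A_i$ be the average of $P_{\varsigma_k}$ over $k<t_i/\tau$. Summing over $k$, we obtain
$$\|V_i-\mathcal A_iu\|\le C\theta/\sqrt{t_i}.\tag{3.4}$$

By Bernstein's inequality,
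$$\|(1-\mathcal A_i)S_{i-1}u\|\le C\lambda_{i-1}t_i^H\|S_{i-1}u\|\le Ci^{-1}\|S_{i-1}u\|.$$
Since $C/i\le\frac12$, it follows that
$$\|S_{i-1}u\|\le2\|S_{i-1}V_i\|+C\theta/\sqrt{t_i}.\tag{3.5}$$
In the same way, $\|(\mathcal A_{j+1}-\mathcal A_j)S_ju\|\le Cj^{-1}\|S_ju\|$. Together with (3.4), and (3.5) for $i=j+1$, this proves (3.1).

*Step 3.* We claim that for $0\le k<t_j/\tau$,
$$\|\mathbb E[F_k(y+MR_{k\tau})\mid\mathcal F_0]\|_q\le\sqrt q\,j^C(\theta+\ell)\sqrt{\tau/(k+1)}.\tag{3.6}$$
For $k\le j^{3/H}$ this follows from the bound on $F_k$. So let $k>j^{3/H}$, and write
$$F_k(y+MR_s)=\tau u(y+M\Pi_k)+F^\circ(y+M\Pi_k),\qquad F^\circ(z)=F_k(z+MA_k)-\tau u(z).$$

The variable $\Pi_k'$ is independent of the pair $(\mathcal F_0,\Pi_k-\Pi_k')$. So the conditional expectation of the first term is at most $\tau\|P_{\varsigma_k'}u\|$.

Let $i$ be the smallest integer with $t_i\le sj^{-3/H}$. Then $j<i\le j'$ and $\lambda_{i-1}s^H\ge j$. The kernel of $P_{\varsigma'_k}(1-S_{i-1})$ therefore has $L^1$ norm at most $Ce^{-j^2/C}\le\tau$. By (3.5),
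$$\|P_{\varsigma'_k}u\|\le\|S_{i-1}u\|+\tau\|u\|\le j^C(\theta+\ell)/\sqrt s .$$

For the second term, let $\mathcal Y_1$ be the Gaussian space of the variables $\xi(g(a)\mathbf 1_{\{a<0<a'<s+\tau\}})$. Let $\mathcal Y_2$ be generated by $\xi$ on $\{a'<0\}\cup\{a<s,\ a'>s+\tau\}$. Then $\mathcal F_0\subset\sigma(\mathcal Y_1,\mathcal Y_2)$. Moreover, $\mathcal Y_2$ contains $\Pi_k$ and is independent of the pair $(\mathcal X,\mathcal Y_1)$.

By (3.3), correlations between $\mathcal X$ and $\mathcal Y_1$ are at most $(k+1)^{-1/2}$. For each $z$, the variable $F^\circ(z)$ is centered and measurable with respect to $\mathcal X$. Lemma A.1 thus gives
$$\|\mathbb E[F^\circ(y+M\Pi_k)\mid\mathcal Y_1,\mathcal Y_2]\|_q\le\sup_z\|\mathbb E[F^\circ(z)\mid\mathcal Y_1]\|_q\le C\theta\sqrt{q\tau/(k+1)}.$$
This proves (3.6).

*Step 4.* For a dyadic interval $L\subset[0,t_j]$ with $|L|\ge\tau$, let $T_L$ be the sum of $F_k(y+MR_{k\tau})$ over $[k\tau,(k+1)\tau]\subset L$. Put $\bar T_L=\mathbb E[T_L\mid\mathcal F_{\inf L}]$. By stationarity and (3.6),
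$$\|\bar T_L\|_q\le\sqrt q\,j^C(\theta+\ell)\sqrt{|L|}.$$
Denote the halves of a dyadic interval $L'\subset L$ by $L_1'$ and $L_2'$. Then
$$T_L=\bar T_L+\sum_{|L'|>\tau}(\bar T_{L'_1}+\bar T_{L'_2}-\bar T_{L'})+\sum_{|L'|=\tau}(T_{L'}-\bar T_{L'}).$$
For each length $|L'|$ the summands are martingale differences, and there are at most $j+1$ lengths. Burkholder's inequality, whose constant is $C\sqrt q$, gives (3.2) for dyadic intervals. A general interval is a union of dyadic ones, at most two of each length. ∎

## 4. Estimates for the conditional kernels

In the first two results of this section we use the notation
$$j_0\le j<j'\le j^+,\qquad T=t_j,\qquad\tau=t_{j'},\qquad n=T/\tau.$$
The *cells* are the intervals $I_k=[k\tau,(k+1)\tau]$, $0\le k<n$. A *block* is a union of consecutive cells.

We consider two systems with steps at most $\tau$ and kernels $K,K'$. The kernels $Q$ and the weights are built from one function $\sigma\in\Sigma(2\Lambda)$, which need not be the coefficient of either system. Put
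$$Z=1+\tau^{-H}\max_k|R_{I_k}|,\qquad\eta=\max_k\big(|K_{I_k}-Q_{I_k}|_{I_k}\vee|K'_{I_k}-Q_{I_k}|_{I_k}\big).$$
The symbol $\mathfrak e$ stands for any random variable of the form
$$C\big(nZ(1+\eta)\big)^c(\eta+\tau^{\rho/2}),$$
where $c$ is an absolute constant. Sums and products of such variables, and their multiples by powers of $n$, are bounded by variables of the same form.

**Lemma 4.1.** *For consecutive blocks $L,L'$ and signed kernels $A,A'$,*
$$|AA'|_{L\cup L'}\le(1+\mathfrak e)|A|_L|A'|_{L'}.\tag{4.1}$$
*Moreover, the following bound holds for $K$, and also for $K'$:*
$$|K_L-Q_L|_L\le C\big(nZ(1+\eta)\big)^c(\eta+\tau^\rho).\tag{4.2}$$

*Proof.* Let $L_1,\dots,L_l$ be consecutive blocks with union $L$, and let $x=y_0,y_1,\dots,y_l$ be points. Put
$$\zeta_i=y_i-y_{i-1}-\sigma(y_{i-1})R_{L_i},\qquad\varpi=1+\sum_i|\zeta_i|/\sqrt\tau.$$
Since $\sum_i|R_{L_i}|\le nZ\tau^H$ and $\sqrt\tau\le\tau^H$, we have $|y_i-x|\le CnZ\tau^H\varpi$. Hence
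$$nZ\tau^{H-1/2}|\sigma(y_i)-\sigma(x)|+\tau^{-1/2}\Big|y_l-x-\sigma(x)R_L-\sum_i\zeta_i\Big|\le C(nZ)^2\tau^\rho\varpi.\tag{4.3}$$
Taking $l=2$ gives (4.1).

For (4.2), fix $x$ and set $M=\sigma(x)$. Let $L^-$ and $L^+$ be the parts of $L$ before and after $I_k$. Then
$$(K_L-Q_L)(x,\cdot)=\sum_{I_k\subset L}Q_{L^-}(K_{I_k}-Q^M_{I_k})K_{L^+}(x,\cdot).$$
By (2.4) and (4.3), the $w_{I_k}$-weighted mass of the middle factor at $y$ is at most
$$\eta+C(nZ)^c\tau^\rho\langle y-x-\sigma(x)R_{L^-}\rangle_\tau^3.$$
Write $K_{L^+}$ as a product of cell kernels. Each has mass one and weighted norm at most $C+\eta$. By (4.3),
$$w_L(x,y_l)\le C(nZ)^c\sum_i\langle\zeta_i\rangle^2_\tau,$$
and in each term of this sum only one factor carries a weight. The first factor $Q_{L^-}$ is Gaussian and has moments of all orders. Integrating from right to left gives (4.2). ∎

The next proposition is the main step of the paper. Up to logarithms, the distance between two kernels grows from scale $\tau$ to scale $T$ only through the difference of the means.

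**Proposition 4.1.** *Let $j\le p\le2p_j$ and $q=c_1p$. Assume that $\|K_{j'}-Q_{j'}\|_{j',q}$ and $\|K'_{j'}-Q_{j'}\|_{j',q}$ are at most $\tau^{\rho/2}$. Set*
$$\theta=\|K_{j'}-K'_{j'}\|_{j',q},\qquad\ell_i=\|S_{i-1}(v_i-v_i')\|.$$
*Then*
$$\|e_j-e_j'\|\le C\big(j^{-1}\ell_{j+1}+\theta/\sqrt{t_j}\big),\tag{4.4}$$
$$\|K_j-K_j'\|_{j,p}\le j^C\Big(\theta+\max_{j<i\le j'}\sqrt{t_i}\,\ell_i\Big).\tag{4.5}$$

*Proof.* Put
$$\Delta_k=K_{I_k}-K'_{I_k},\qquad\Theta=\max_k|\Delta_k|_{I_k},\qquad D_k(y)=\int(z-y)\,\Delta_k(y,dz).$$
Since $\Delta_k(y,\cdot)$ has total mass zero, $|D_k|\le\sqrt\tau\,|\Delta_k|_{I_k}$.

We have $n^{1/q}\le2$. So $\|\Theta\|_q\le2\theta$, $\|\eta\|_q\le4\tau^{\rho/2}$ and $\|Z\|_q\le C\sqrt q$. Also $n^{c_0}\le Ct_j^{-\varepsilon/4}$. Hölder's inequality then gives $\|\mathfrak e\|_{2p}\le1$.

*Step 1.* Let $t\le T$ be a multiple of $\tau$. For $k<t/\tau$, put $L^-=[0,k\tau]$ and $L^+=[(k+1)\tau,t]$. By telescoping and Lemma 4.1, in the norm $|\cdot|_{[0,t]}$,
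$$K_{[0,t]}-K'_{[0,t]}=\sum_kK'_{L^-}\Delta_kK_{L^+}=\sum_kQ_{L^-}\Delta_kQ_{L^+}+O(\mathfrak e\Theta).\tag{4.6}$$

To freeze the coefficient, fix $x_0$ and set
$$M=\sigma(x_0),\qquad\psi(y)=\big(1-\tau^{\rho/2-H}\operatorname{dist}(y,x_0+2\pi\mathbb Z^d)\big)_+ .$$
For every $x$, and every $G$ with $|G(y)|\le\langle y-x-MR_{L^-}\rangle_\tau^2$, we have
$$|\psi(x)\,Q_{L^-}G(x)-Q^M_{L^-}(\psi G)(x)|\le\mathfrak e.\tag{4.7}$$
Indeed, $\psi(x)\ne0$ implies $|\sigma(x)-M|\le C\tau^{H\gamma-\rho/2}$, so (2.4) allows us to replace $Q$ by $Q^M$. We then use $|\psi(x)-\psi(y)|\le\tau^{\rho/2-H}|x-y|$.

*Step 2.* We identify the means. Apply (4.6) to the function $z\mapsto z-x-\sigma(x)R_{[0,t]}$. The kernel $Q_{L^+}$ maps it to $z+\sigma(z)R_{L^+}$ plus a constant. By (4.3), the integral of the latter against $\Delta_k(y,dz)$ is $D_k(y)+O(\sqrt\tau\,\mathfrak e\Theta)$. Using (4.7) and taking expectations, we get for all $x$
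$$\psi(x)(\mu_t-\mu_t')(x)=\sum_{k<t/\tau}\mathbb E(\psi D_k)(x+MB_{k\tau})+O(\sqrt\tau\,\theta).$$

The functionals $F_k=\psi D_k$ satisfy the assumptions of Proposition 3.1. In its notation, we have shown that
$$\|V_i-\psi\,(v_i-v'_i)\|\le C\theta/\sqrt{t_i},\qquad j\le i\le j'.$$
Evaluating at $x_0$, which is arbitrary, also gives $\|v_i-v_i'\|\le C\theta/\sqrt\tau$. For $l\ge j$, the commutator of $S_l$ with multiplication by $\psi$ has norm at most
$$C\lambda_l^{-1}\tau^{\rho/2-H}\le Cjn\tau^{\rho/2}\le n^{-1/2}.$$
Therefore
$$\|S_{i-1}V_i\|\le\ell_i+C\theta/\sqrt{t_i}\qquad(j<i\le j'),\tag{4.8}$$
and
$$(e_j-e_j')(x_0)=S_j(V_{j+1}-V_j)(x_0)+O(\theta/\sqrt{t_j}).$$
Now (4.4) follows from (3.1).

*Step 3.* Take $t=T$ and $I=[0,T]$. Let $|x-x_0|\le\tau^H$, and let $f$ be a function with $|f|\le w_I(x,\cdot)$. For $0<s\le T$ define
$$\varphi_s(z)=\mathbb E_Wf(z+MR_I+MW_s),$$
where only $W$ is averaged. Since $|(M-\sigma(x))R_I|\le\mathfrak e\sqrt\tau$,
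$$|\nabla^i\varphi_s(z)|\le(C+\mathfrak e)s^{-i/2}\langle z-x\rangle_T^2,\qquad0\le i\le3.\tag{4.9}$$

For $0<k<n-1$, put $s=s_k=|L^+|=(n-1-k)\tau$ and
$$\zeta^-=y-x-\sigma(x)R_{L^-},\qquad\zeta=z-y-\sigma(y)R_{I_k},\qquad\bar y=y-MR_{L^-}.$$
Note that $|\bar y-x-\zeta^-|\le\mathfrak e\sqrt\tau$. We claim that
$$|Q_{L^+}f(z)-\varphi_s(\bar y)-\zeta\cdot\nabla\varphi_s(\bar y)|\le(C\tau/s+\mathfrak e)\langle\zeta^-\rangle_T^5\langle\zeta\rangle_\tau^2.\tag{4.10}$$

If $|\zeta|>\sqrt T$, then by (4.3) and (4.9) each of the three terms on the left is at most $(C+\mathfrak e)\langle\zeta^-\rangle^2_T|\zeta|^2/s$.

Suppose $|\zeta|\le\sqrt T$. The quantities $Q_{L^+}f(z)$ and $\varphi_s(\bar y+\zeta)$ are Gaussian averages of $f$ with matrices $\sigma(z)$ and $M$. Their centers differ by
$$(\sigma(y)-M)R_{I_k}+(\sigma(z)-M)R_{L^+}.$$
By (2.4) and (4.3), the two averages differ by at most $\mathfrak e\langle\zeta^-\rangle_T^5$. Taylor's formula and (4.9) complete the proof of (4.10).

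Insert (4.10) in (4.6). The term $\varphi_s(\bar y)$ is annihilated by $\Delta_k$, and $\zeta$ integrates to $D_k(y)$. We have $\sum_k\tau/s_k\le Cj$, and the terms $k=0$ and $k=n-1$ are at most $(C+\mathfrak e)\Theta$ by (4.1). Using (4.7) and $1-\psi(x)\le\tau^{\rho/2}$, we arrive at
$$(K_I-K'_I)f(x)=\sum_{k=1}^{n-2}\int\Phi_k(y)\cdot F_k(y-MR_0+MR_{k\tau})\,dy+O\big((Cj+\mathfrak e)\Theta\big).\tag{4.11}$$
Here $\Phi_k(y)=g_{k\tau}(y-x)\nabla\varphi_{s_k}(y)$, and $g_t$ is the density of $MW_t$.

*Step 4.* Let $x_0$ range over a $\tau^H$-net of the torus $\mathbb T^d$ with at most $C\tau^{-d}$ points. Set
$$\Gamma=\max_{x_0}\max_{k_1<k_2}\frac1{\sqrt{(k_2-k_1)\tau}}\Big\|\sum_{k_1\le k<k_2}F_k(\cdot+MR_{k\tau})\Big\|_{L^q(\mathbb T^d)}.$$
The maximum has at most $C\tau^{-d-2}$ terms, and $\tau^{-1/q}\le4$. So (3.2), (4.8) and Fubini's theorem give
$$\|\Gamma\|_q\le j^C\Big(\theta+\max_{j<i\le j'}\sqrt{t_i}\,\ell_i\Big).$$
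The random translation by $MR_0$ in (4.11) does not change norms in $L^q(\mathbb T^d)$.

Suppose that $|\Phi(y)|\le\beta t^{-d/2}e^{-|y-x|^2/(Ct)}$ for some $t\in[\tau,T]$. For periodic $G$, Jensen's inequality gives
$$\Big|\int\Phi\cdot G\Big|\le C\beta t^{-d/(2q)}\|G\|_{L^q(\mathbb T^d)}\le C\beta\|G\|_{L^q(\mathbb T^d)}.$$
By (4.9), this applies to $\Phi_k$ with $\beta=(C+\mathfrak e)s_k^{-1/2}$. Since $g_t$ and $\varphi_s$ solve heat equations, it applies to $\Phi_{k+1}-\Phi_k$ with the same $\beta$ divided by $k\wedge(n-1-k)$.

Divide $\{1,\dots,n-2\}$ into at most $Cj$ runs of consecutive integers, so that the length of each run is at most $k\wedge(n-1-k)$ for every $k$ in it. By summation by parts, each run contributes at most $(C+\mathfrak e)\Gamma$ to (4.11). The bound is uniform in $x$ and $f$, so
$$|K_I-K_I'|_I\le j(C+\mathfrak e)(\Theta+\Gamma).$$
This implies (4.5). ∎

Our first application shows that a bound on the means forces the kernels to be nearly Gaussian.

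**Lemma 4.2.** *Let $r\in\{\rho-\varepsilon,\rho-2\varepsilon\}$ and $j_0\le j\le N$. Let $(h,\sigma,b)$ be a system with $\sigma\in\Sigma(2\Lambda)$. Assume that*
$$\|S_{i-1}v_i\|\le2C_St_i^{r-1/2}\qquad\text{for }j<i\le N,$$
*and that $\|b\|\le h^{r-1/2}$ if $h>0$. Then, for a constant $C_1$ and all $i\ge j$,*
$$\|K_i-Q_i\|_{i,2p_i}\le i^{C_1}t_i^r\quad(i\le N),\qquad\|e_i\|\le Ci^{-1}t_i^{r-1/2}\quad(i^+\le N).$$

*Proof.* We use downward induction on $i$. If $h>0$, then (2.4) gives $|K_N-Q_N|_{[0,h]}\le Ch^r$ for every realization of $R$. If $h=0$, the first estimate holds for all large $i$ by Lemma A.2.

Let $i<N$, and put $i'=i^+\wedge N$ and $\theta=\|K_{i'}-Q_{i'}\|_{i',2c_1p_i}$. If $i'=i^+$, the induction hypothesis gives
$$\theta\le(i')^{C_1}t_{i'}^r\le t_i^r/i.$$
Otherwise $\theta\le Ch^r\le Ct_i^r$. In both cases $\theta\le t_{i'}^{\rho/2}$.

We compare with the system $(t_{i'},\sigma,0)$, whose cell kernels equal $Q$. Apply (4.2) to this system alone, with $\eta=0$. With (2.3), this gives
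$$\sqrt{t_l}\,\|v_l'\|\le\|K_l'-Q_l\|_{l,2p_i}\le i^Ct_i^{\rho-\varepsilon/4}\le t_i^r/i,\qquad i\le l\le i'.$$
Both estimates now follow from Proposition 4.1 with $p=2p_i$, provided $C_1$ exceeds the exponent in (4.5) by one. ∎

An admissible system satisfies these assumptions with $r=\rho-2\varepsilon$ and $j=j_0$. Hence
$$\|K_j-Q_j\|_{j,2p_j}\le j^{C_1}t_j^{\rho-2\varepsilon},\qquad j_0\le j\le N.\tag{4.12}$$

## 5. A limit theorem for admissible systems

The following theorem describes all limits of admissible systems.

**Theorem 5.1.** *Let $\mathcal S_n=(h_n,\sigma_n,b_n)$ be admissible, with $h_n\to0$ and $\sigma_n\to\sigma$ uniformly. The following are equivalent:*

(a) *for every $x$, the processes $X^{n,x}$ converge in law in $C([0,1])$;*

(b) *$\mu^n_{t_j}(x)$ converges for every $x$ and every $j\ge j_0$;*

(c) *$\mathbf b(\mathcal S_n)$ converges in the sense of distributions to some $\mathbf b$.*

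*In this case $(X^{n,x},B)$ converges in law. The limit $\mathbb P^{\sigma,\mathbf b}_x$ depends only on $x$, $\sigma$ and $\mathbf b$, and different $\mathbf b$ give different families $(\mathbb P_x^{\sigma,\mathbf b})_x$.*

*Under $\mathbb P^{\sigma,\mathbf b}_x$, the conditional law of $X|_{[0,t]}$ given $B$ depends only on $B|_{[0,t]}$. For every $p<\infty$,*
$$\|X_t-X_s-\sigma(X_s)(B_t-B_s)\|_p\le C_p|t-s|^{H(1+\gamma)-3\varepsilon}.\tag{5.1}$$

**Remark 5.1.** By (2.1), an elliptic equation (1.1) with smooth periodic coefficients is admissible once $\Lambda$ and $j_0$ are large. A constant sequence then shows that its law is one of the $\mathbb P^{\sigma,\mathbf b}_x$. So these measures extend the rough path solutions. The label $\mathbf b$ depends on the conventions $\chi$ and $j_0$, whereas the description of a limit by $\sigma$ and its means does not.

The proof uses a stability estimate and a moment estimate.

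**Lemma 5.1.** *Let $N\ge2j_0$ be an integer. Let $\mathcal S,\mathcal S'$ be admissible, with steps at most $t_N$ and $\|\sigma-\sigma'\|\le\Lambda t_N^{H\gamma}$. Put*
$$\beta=\max_{j_0<l\le N^-}\|S_{l-1}(\mathbf b(\mathcal S)-\mathbf b(\mathcal S'))\|.$$
*Then for $j_0\le j\le N$ and every common starting point,*
$$d_{TV}\big((X_{kt_j})_{k\le2^j},(X'_{kt_j})_{k\le2^j}\big)\le2^j\big(\beta+t_N^{\rho-5\varepsilon}\big).$$

*Proof.* We build $Q$ and the weights from $\sigma$. On an interval $I$ of length $t_j\ge t_N$, replacing $\sigma'$ by $\sigma$ moves the center by at most $\Lambda t_j^{1/2+\rho}|R_I|/t_j^H$. So (4.12), (2.4) and Hölder's inequality give
$$\|K_j-Q_j\|_{j,p_j}\vee\|K'_j-Q_j\|_{j,p_j}\le t_j^{\rho-3\varepsilon},\qquad j_0\le j\le N.$$

Let $\ell_j$ be as in Proposition 4.1, and set
$$d_j=\|K_j-K_j'\|_{j,p_j},\qquad Y=t_N^{\rho-5\varepsilon},\qquad U=\max_{j_0<l\le N^-}t_l^{1/2-\varepsilon}\ell_l.$$
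For $N^-<j\le N$, the previous bound and admissibility give
$$d_j\vee\sqrt{t_j}\,\ell_j\le2t_j^{\rho-3\varepsilon}\le Yt_j^\varepsilon.$$
For $j\le N^-$, Proposition 4.1 applies with $j'=j^+$ and $p=p_j$. It yields $d_j\le j^C(d_{j^+}+(U+Y)t_j^\varepsilon)$. Downward induction, followed by (4.4), gives
$$d_j\le2j^C(U+Y)t_j^\varepsilon,\qquad\|e_j-e_j'\|\le Cj^{-1}(U+Y)t_j^{\varepsilon-1/2}.$$

Insert the second bound in (2.2) and sum the geometric series. We obtain
$$U\le\beta+Cj_0^{-1}(U+Y)\le\beta+\tfrac12(U+Y).$$
Thus $U+Y\le2(\beta+Y)$, and so $d_j\le\beta+Y$. Given $R$, the two sampled processes are Markov chains with $2^j$ steps. The lemma follows by telescoping. ∎

**Lemma 5.2.** *Let $p\ge2$. Uniformly over admissible systems with sufficiently small step,*
$$\|X_t-X_s\|_p\le C_p|t-s|^H.$$
*Moreover, (5.1) holds for dyadic $s,t$, which must lie on the grid when $h>0$.*

*Proof.* Put $\vartheta=\frac12+\rho-3\varepsilon>\frac12$, and choose $j\ge j_0$ with $p_j\ge p$. We consider dyadic intervals $L=[s,t]$ with $h\le|L|\le t_j$. Let $U$ be the supremum of $\|X_L\|_p/|L|^H$ over these intervals. It is finite; for $h=0$ this follows from (2.1).

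Let $\mathcal G_s$ be generated by $R$ and $W|_{[0,s]}$, and define
$$Y_L=\mathbb E[X_L\mid\mathcal G_s]+\sigma(X_s)W_L.$$
Then $Y_L-\sigma(X_s)B_L$ is the first moment of $(K_L-Q_L)(X_s,\cdot)$. By (4.12), its $L^p$ norm is at most $|L|^\vartheta$.

Let $L_1,L_2$ be the halves of $L$. The variable $Y_{L_1}+Y_{L_2}-Y_L$ is $\mathcal G_t$-measurable and centered given $\mathcal G_s$. Since $\sigma$ is Hölder continuous of order $\gamma-\varepsilon<1$, Hölder's inequality gives
$$\|Y_{L_1}+Y_{L_2}-Y_L\|_p\le C_p(1+U^{\gamma-\varepsilon})|L|^\vartheta.$$

The sums of $Y$ over finer and finer dyadic partitions of $L$ tend to $X_L$. For $h>0$ they equal $X_L$ at mesh $h$. For $h=0$ the errors on subintervals $L'$ are martingale differences of size $|L'|^{2H'}$, and $2H'>\frac12$. Applying Burkholder's inequality at each mesh size and summing, we get
$$\|X_L-\sigma(X_s)B_L\|_p\le C_p(1+U^{\gamma-\varepsilon})|L|^\vartheta.$$
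Hence $U\le C_p(1+U^{\gamma-\varepsilon})$, and so $U\le C_p$.

This proves both bounds for dyadic intervals. They extend to the stated $s,t$ by decomposing $[s,t]$ into dyadic intervals, at most two of each length below $t_j$. Within one step of a scheme, the first bound follows from $\|b\|\le h^{-1/2}$. ∎

*Proof of Theorem 5.1.* By Lemma 5.2 with $p>1/H$, the processes $X^{n,x}$ are tight and their marginals are uniformly integrable. So (a) implies (b).

Each Fourier coefficient of $\mathbf b(\mathcal S_n)$ involves finitely many of the $v_j$, and these distributions are bounded in $C^{\alpha-3\varepsilon/H}$. So (b) implies (c) by dominated convergence.

Assume (c). Apply Lemma 5.1 to $\mathcal S_n$ and $\mathcal S_{n'}$, let $n,n'\to\infty$, and then let $N\to\infty$. The marginals at any finite set of dyadic times are thus Cauchy in total variation. With tightness, this gives (a).

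To include $B$, fix $\delta>0$ and an independent copy $B'$ of $B$. The pair $(X^n,B+\delta B')$ is a system driven by $(B,B')$, with mean displacement $(\mu^n,0)$ and diffusion coefficient
$$\begin{pmatrix}\sigma_n&0\\ \mathrm{Id}&\delta\,\mathrm{Id}\end{pmatrix}.$$
For large $n$ it is admissible, with larger values of $\Lambda$ and $j_0$ depending on $\delta$. It satisfies (b), so it converges in law. Letting $\delta\to0$ proves the convergence of $(X^n,B)$.

Interlacing two sequences with the same $\sigma$ and $\mathbf b$ shows that they have the same limit. Conversely, the limit laws determine the limits of the means, and these determine $\mathbf b$.

The bound (5.1) passes to the limit at dyadic times by Fatou's lemma, and then to all times by continuity.

Finally, let $F$ be bounded and continuous, and let $G$ be bounded and measurable. Each approximation satisfies
$$\mathbb E[F(X|_{[0,t]})G(B)]=\mathbb E\big[F(X|_{[0,t]})\,\mathbb E[G(B)\mid B|_{[0,t]}]\big].$$
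This identity passes to the limit because the law of $B$ does not depend on $n$. ∎

## 6. Rate of convergence for the renormalized Euler scheme

We now show that the effective drift can be prescribed. For $h=t_N$ put $J=N^-$. Let $\sigma_h$ be the convolution of $\sigma$ with a standard nonnegative mollifier supported in the ball of radius $t_J^H$.

**Theorem 6.1.** *Let $\sigma\in\Sigma(\Lambda)$ and $\|\mathbf b\|_{C^\alpha}\le\Lambda$. For every $h=t_N$ with $N\ge3j_0$, there are trigonometric polynomials $b_h$ and $\tilde b_h$ such that the Euler scheme $(h,\sigma,b_h)$ and the smooth equation $(0,\sigma_h,\tilde b_h)$ are admissible and satisfy*
$$S_{J-1}\mathbf b(\mathcal S)=S_{J-1}\mathbf b.\tag{6.1}$$
*Let $X^h$ be either process, started at $x$. Then $(X^h,B)$ converges in law to $\mathbb P_x^{\sigma,\mathbf b}$. For dyadic times $s_1,\dots,s_k$ there is a constant $C$, depending also on these times, such that*
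$$\sup_xd_{TV}\big((X^h_{s_1},\dots,X^h_{s_k}),(X_{s_1},\dots,X_{s_k})\big)\le Ch^{H(1+\gamma)-1/2-6\varepsilon}.$$

*Proof.* Put $r=\rho-\varepsilon$. Let $\mathcal V$ be the finite-dimensional space of $\mathbb R^d$-valued trigonometric polynomials with frequencies at most $2^{H/2}\lambda_J$. To $b\in\mathcal V$ we associate either the system $(h,\sigma,b)$ or the system $(0,\sigma_h,b)$. Note that $\sigma_h\in\Sigma(2\Lambda)$ and $\|\sigma_h-\sigma\|\le\Lambda t_J^{H\gamma}$. In both cases each $v_i$ depends continuously on $b$ in the supremum norm, by dominated convergence.

*Step 1.* We show that if $b\in\mathcal V$ and $\|b\|\le t_J^{r-1/2}$, then
$$\|v_i-b\|\le CJ^{-1}t_i^{r-1/2},\qquad i\ge J.\tag{6.2}$$
Bernstein's inequality gives $\|\nabla b\|\le C\lambda_J\|b\|$.

For the scheme we may assume $i\le N$. Put $t=t_i$ and $n=t/h\le Ct^{-\kappa}$. For $k\le n$, the triangle inequality gives $\|X_{kh}-x\|_2\le Cnt^H$. Therefore
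$$\sum_{k<n}\big\|(\sigma(X_{kh})-\sigma(x))B_{[kh,(k+1)h]}\big\|_1\le Cn^2t^{1/2+\rho}.$$
This improves the first bound to $\|X_{kh}-x\|_1\le Ct^H$. It follows that
$$\|v_i-b\|\le C\lambda_Jt^H\|b\|+Cn^2t^{\rho-1/2},\tag{6.3}$$
which implies (6.2).

For the smooth equation, consider $t^{-H}(X_{ts}-x)$ for $s\in[0,1]$. It solves an equation driven by an fBm, with coefficients $t^{1-H}b(x+t^H\cdot)$ and $\sigma_h(x+t^H\cdot)$. These are bounded in $C^6$, and the derivatives of the second are $O(t^{H\gamma})$. So (2.1) gives (6.3) with $n=1$, for every $i\ge J$.

*Step 2.* Define continuous maps from $\mathcal V$ to $\mathcal V$ by $f_i(b)=e_i$ for $j_0\le i<J$, and $f_J(b)=S_J(b-v_J)$. We shall solve
$$b=S_J\mathbf b+\sum_{i=j_0}^Jf_i(b).\tag{6.4}$$
The counterterms $f_i$ are switched on one at a time, starting with the finest. For $j_0\le j\le J$ and $s\in[0,1]$, set
$$\Psi_{j,s}(b)=b-S_J\mathbf b-sf_j(b)-\sum_{j<i\le J}f_i(b).$$
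Consider the bounded open sets
$$\Omega_j=\big\{b\in\mathcal V:\ \|b\|<t_J^{r-1/2},\ \ \|S_{l-1}v_l\|<t_l^{r-1/2}\text{ for }j<l\le J\big\}.$$

On $\overline\Omega_j$ the assumptions of Lemma 4.2 hold; for indices above $J$ this follows from (6.2). That lemma and (6.2) give
$$\|f_i(b)\|\le Cj_0^{-1}t_i^{r-1/2},\qquad j\le i\le J.\tag{6.5}$$
Since $\alpha<0$, we also have
$$\|S_l\mathbf b\|\le C\lambda_l^{-\alpha}\le Ct_l^\varepsilon\,t_l^{r-1/2}.\tag{6.6}$$

Suppose that $b\in\overline\Omega_j$ and $\Psi_{j,s}(b)=0$. Then (6.5) and (6.6) give $\|b\|\le\frac12t_J^{r-1/2}$. By telescoping,
$$S_{l-1}\sum_{l\le i\le J}f_i=S_{l-1}(b-v_l).$$
Applying $S_{l-1}$ to the equation therefore gives
$$S_{l-1}v_l=S_{l-1}\Big(\mathbf b+sf_j+\sum_{j<i<l}f_i\Big),\qquad j<l\le J.\tag{6.7}$$
The right side has norm at most $\frac12t_l^{r-1/2}$. So $b\in\Omega_j$, and $\Psi_{j,s}$ has no zero on $\partial\Omega_j$.

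If moreover $s=1$ and $j>j_0$, the same computation with $l=j$ gives $S_{j-1}v_j=S_{j-1}\mathbf b$. In that case $b\in\Omega_{j-1}$.

Since $\Psi_{j,1}=\Psi_{j-1,0}$, homotopy invariance and excision for the Brouwer degree give
$$\deg(\Psi_{j,0},\Omega_j,0)=\deg(\Psi_{j,1},\Omega_j,0)=\deg(\Psi_{j-1,0},\Omega_{j-1},0).$$
The map $\Psi_{J,0}$ is a translation whose zero lies in the ball $\Omega_J$, so its degree is one. Hence $\Psi_{j_0,1}$ has a zero in $\Omega_{j_0}$, and this zero solves (6.4).

*Step 3.* The resulting system is admissible by Lemma 4.2 and (2.3), together with $v_i=b$ for $i\ge N$ in the case of the scheme. Comparing (6.7) for $l=J$ with (2.2) proves (6.1). So condition (c) of Theorem 5.1 holds, and both approximations converge to $\mathbb P^{\sigma,\mathbf b}_x$.

For the rate, compare either approximation with the scheme of step $h'<h$. Apply Lemma 5.1 with $J$ in place of $N$. By (6.1) we have $\beta=0$. The distance is therefore at most
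$$Ct_J^{\rho-5\varepsilon}\le Ch^{\rho-6\varepsilon}.$$
Let $h'\to0$ and use the lower semicontinuity of total variation. ∎

**Remark 6.1.** If all systems have the same constant elliptic $\sigma$, Theorems 5.1 and 6.1 hold for every $H\in(0,\frac12)$ and every $\rho\in(0,\frac12)$. One replaces $H(1+\gamma)$ by $\frac12+\rho$ and takes $\alpha=(\rho-\frac12)/H$.

Indeed, Section 3 uses only $H<\frac12$. All differences of values of $\sigma$ vanish, and one may take $\psi=1$ in Proposition 4.1. Equation (1.1) needs no rough path, and $X_L-\sigma B_L=O(|L|)$, so $2H'$ can be replaced by $1$ in Lemmas 5.2 and A.2. Thus every effective drift of regularity $\alpha>-\frac1{2H}$ is attained.

## 7. The case $\gamma<\frac1{2H}-1$

Below (1.3), control of the means does not even give tightness.

**Proposition 7.1.** *Let $0<\gamma<\frac1{2H}-1$ and $d=m=2$. There are smooth periodic $\sigma_h$, bounded in $C^\gamma$ and converging uniformly to the identity, such that the schemes $(h,\sigma_h,0)$ have $\mu_t\equiv0$ and the laws of $X^h_1$, started at $0$, are not tight.*

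*Proof.* Put $q=\lceil h^{-H}\rceil$ and
$$\sigma_h(x)=\operatorname{diag}\big(1,\ 1+q^{-\gamma}\sin(qx_1)\big).$$
The first coordinate of the scheme is $x_1+B^1$. Given $B^1$, the increments of the second coordinate are centered Gaussian. So $\mu_t\equiv0$.

Start at $0$. Let $a_k=1+q^{-\gamma}\sin(qB^1_{kh})$ for $0\le k<1/h$, and $a_k=0$ for other $k\in\mathbb Z$. Let $r(\cdot)$ be the covariance of the unit increments of an fBm. Since $H<\frac12$, we have $r(l)<0$ for $l\ne0$ and $\sum_lr(l)=0$. The conditional variance of the second coordinate at time $1$ is therefore
$$\frac{h^{2H}}2\sum_{k\ne l}|r(k-l)|(a_k-a_l)^2\ge|r(1)|\,q^{-2\gamma}h^{2H-1}\,\Xi,$$
where
$$\Xi=h\sum_{k=0}^{1/h-2}\big(\sin(qB^1_{(k+1)h})-\sin(qB^1_{kh})\big)^2\le4.$$

The correlation between $B^1_{kh}$ and the next increment is at most $\frac12$ in absolute value. So given $B^1_{kh}$, the variable $qB^1_{(k+1)h}$ is Gaussian with variance in $[\frac34,4]$. It follows that $\mathbb E\Xi\ge\delta$ for some $\delta>0$ independent of $h$. Hence $\mathbb P(\Xi\ge\delta/2)\ge\delta/8$.

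Finally, $q^{-2\gamma}h^{2H-1}\sim h^{2H(1+\gamma)-1}\to\infty$. The conditional variance thus diverges with probability bounded away from zero, which rules out tightness. ∎

## Appendix

### A.1. Conditional expectations between Gaussian spaces

**Lemma A.1.** *Let $\mathcal X,\mathcal Y$ be closed subspaces of a Gaussian Hilbert space whose mutual correlations are at most $\varrho$. If $F$ is centered and $\sigma(\mathcal X)$-measurable, then for $q\ge2$,*
$$\|\mathbb E[F\mid\mathcal Y]\|_q\le\sqrt q\,\varrho\,\|F\|_q.$$

*Proof.* We may assume $\sqrt q\,\varrho<1$. The conditional expectation is the second quantization $\Gamma(P)$ of the projection $P:\mathcal X\to\mathcal Y$, and
$$\Gamma(P)=\Gamma(q^{-1/2}\mathrm{Id})\,\Gamma(\sqrt q\,P).$$
On centered variables in $L^2$, the right factor has norm at most $\sqrt q\,\varrho$. By Nelson's hypercontractivity theorem, the left factor is a contraction from $L^2$ to $L^q$. See [14], Chapters 4 and 5. ∎

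### A.2. Kernels of smooth equations

The next argument adapts the one-step approximation of Debussche and Fournier [7].

**Lemma A.2.** *Let $(0,\sigma,b)$ be a system with $\sigma\in\Sigma(2\Lambda)$, and let $\frac14<H'<H$. There is a constant $C'$, depending on the system and on $H'$, such that for all $j$ and all $p\ge1$,*
$$\|K_j-Q_j\|_{j,p}\le C'p^{C'}t_j^{2H'-1/2}.$$

Since $\rho\le2H-\frac12$, we can choose $H'$ with $2H'-\frac12>\rho-\varepsilon$. This is the choice used in Lemma 4.2.

*Proof.* Put $t=t_j$, $I=[0,t]$ and $L_l=[t-2^{-l}t,t]$. The kernels $A_l=K_{I\setminus L_l}Q_{L_l}$ satisfy $A_0=Q_I$ and converge weakly to $K_I$.

Enlarge $\mathcal N\ge1$ in (2.1) so that it also bounds the $H'$-Hölder norms of $B$ and $R$. Its moments still grow polynomially in $p$.

Let $s$ and $u$ be the left endpoint and the midpoint of $L_l$. Condition on $R$ and on $W|_{[0,u]}$. The variables defining $A_{l+1}(x,\cdot)$ and $A_l(x,\cdot)$ are then Gaussian, with matrices $\sigma(X_u)$ and $\sigma(X_s)$. Their centers are
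$$X_u+\sigma(X_u)R_{[u,t]}\qquad\text{and}\qquad X_s+\sigma(X_s)\big(B_{[s,u]}+R_{[u,t]}\big).$$
By (2.1), the centers differ by at most $C'\mathcal N^2|L_l|^{2H'}$, and the matrices by at most $C'\mathcal N|L_l|^{H'}$. Both centers lie within $C'(\mathcal N^2t^{2H'}+|W_u|)$ of $x+\sigma(x)R_I$. Hence (2.4) gives
$$|A_{l+1}-A_l|_I\le C'\,\mathbb E\big[\mathcal N^{10}\langle W_u\rangle_t^2\mid R\big]\,|L_l|^{2H'-1/2}.$$
Sum over $l$ and use lower semicontinuity. ∎

## References

[1] Bricmont, J. and Kupiainen, A. (1991). Random walks in asymmetric random environments. *Comm. Math. Phys.* **142** 345–420.

[2] Butkovsky, O. and Mytnik, L. (2024). Weak uniqueness for singular stochastic equations. arXiv:2405.13780.

[3] Cannizzaro, G. and Chouk, K. (2018). Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. *Ann. Probab.* **46** 1710–1763.

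[4] Catellier, R. and Gubinelli, M. (2016). Averaging along irregular curves and regularisation of ODEs. *Stochastic Process. Appl.* **126** 2323–2366.

[5] Coutin, L. and Qian, Z. (2002). Stochastic analysis, rough path analysis and fractional Brownian motions. *Probab. Theory Related Fields* **122** 108–140.

[6] Davie, A. M. (2008). Differential equations driven by rough paths: An approach via discrete approximation. *Appl. Math. Res. Express*, Art. ID abm009.

[7] Debussche, A. and Fournier, N. (2013). Existence of densities for stable-like driven SDE's with Hölder continuous coefficients. *J. Funct. Anal.* **264** 1757–1778.

[8] Delarue, F. and Diel, R. (2016). Rough paths and 1d SDE with a time dependent distributional drift: Application to polymers. *Probab. Theory Related Fields* **165** 1–63.

[9] Friz, P. K., Hocquet, A. and Lê, K. (2021). Rough stochastic differential equations. arXiv:2106.10340.

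[10] Friz, P. and Riedel, S. (2014). Convergence rates for the full Gaussian rough paths. *Ann. Inst. Henri Poincaré Probab. Stat.* **50** 154–194.

[11] Friz, P. K. and Victoir, N. B. (2010). *Multidimensional Stochastic Processes as Rough Paths*. Cambridge Univ. Press, Cambridge.

[12] Hairer, M. (2024). Renormalisation in the presence of variance blowup. arXiv:2401.10868.

[13] Hu, Y., Liu, Y. and Nualart, D. (2016). Rate of convergence and asymptotic error distribution of Euler approximation schemes for fractional diffusions. *Ann. Appl. Probab.* **26** 1147–1207.

[14] Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge Univ. Press, Cambridge.

[15] Kupiainen, A. (2016). Renormalization group and stochastic PDEs. *Ann. Henri Poincaré* **17** 497–535.

[16] Lê, K. (2020). A stochastic sewing lemma and applications. *Electron. J. Probab.* **25**, Paper No. 38.

[17] Liu, Y. and Tindel, S. (2019). First-order Euler scheme for SDEs driven by fractional Brownian motions: The rough case. *Ann. Appl. Probab.* **29** 758–826.

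[18] Matsuda, T. and Mayorcas, A. (2023). Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

[19] Mikulevičius, R. and Platen, E. (1991). Rate of convergence of the Euler approximation for diffusion processes. *Math. Nachr.* **151** 233–239.

[20] Song, K., Ling, C., Wang, H. and Wang, S. (2026). Singular drifts and multiplicative fractional noise: Euler and Milstein schemes. arXiv:2612.21290.

[21] Stroock, D. W. and Varadhan, S. R. S. (1979). *Multidimensional Diffusion Processes*. Springer, Berlin.

[22] Takenaka, S. (1991). Integral-geometric construction of self-similar stable processes. *Nagoya Math. J.* **123** 1–12.
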